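\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Isom}{\mathrm{Isom}}

\title{Intersections in hyperbolic manifolds without compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that oriented hyperbolic $n$--manifolds with a given finitely
presented fundamental group with finite Betti numbers realize only finitely
many intersection pairings. Nothing is assumed about splittings of the group
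or convergence of its representations. The analogous statement for pinched
negative curvature is false, and our examples disprove a conjecture of
Kapovich.
\end{abstract}

\section{Introduction}

By a {\it hyperbolic manifold} we mean a complete Riemannian manifold covered
by a real, complex, quaternionic or Cayley hyperbolic space. When the volume
is infinite, the fundamental group determines the homology but not the
intersection numbers. Following Belegradek~\cite{B1}, we call a homotopy
equivalence of oriented $n$--manifolds {\it intersection preserving} if it
respects the intersection number $\alpha\cdot\beta$ of every pair of homology
classes of complementary degrees.

Let $\pi$ be a group with a finite classifying space. It is proved
in~\cite{B1} that a precompact set of discrete faithful representations of
$\pi$ gives finitely many intersection preserving homotopy types. As a
consequence, there are finitely many types altogether when $\pi$ has no
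splitting over a virtually nilpotent subgroup. We prove that neither
hypothesis is needed.

\begin{thm}\label{T:finite}
Let $\pi$ be a finitely presented group with finite Betti numbers. For each
$n$, the oriented hyperbolic $n$--manifolds with fundamental group isomorphic
to $\pi$ represent only finitely many intersection preserving homotopy types.
\end{thm}

Outside degree one, the intersection numbers themselves are bounded.

\begin{thm}\label{T:bound}
Let $\pi$ be finitely presented, and let $\alpha\in H_p(\pi)$ and
$\beta\in H_q(\pi)$ with $p,q\ge2$. There is a constant $C$ such that
$|\rho_*\alpha\cdot\rho_*\beta|\le C$ for every oriented hyperbolic
$(p+q)$--manifold $N$ and every isomorphism $\rho\colon\pi\to\pi_1(N)$.
\end{thm}

The restriction on the degrees cannot be dropped, as one sees by applying
automorphisms to the fundamental group of a twice punctured torus. The
following consequence is proved in~\cite{B1} for negatively curved $M$ of
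dimension at least three.

\begin{cor}\label{C:bundles}
Let $M$ be any closed connected manifold, and fix $n$. Up to isomorphism,
only finitely many orientable vector bundles occur as normal bundles of
$\pi_1$--injective embeddings of $M$ in hyperbolic $n$--manifolds.
\end{cor}

For instance, the Euler number of a complex hyperbolic plane bundle over a
closed surface is bounded in terms of the genus.

Two other papers are close to ours. Kapovich~\cite{Kap} bounded the
intersection number of two incompressible surfaces in a {\it real} hyperbolic
$4$--manifold in terms of their genera. Belegradek~\cite{B2} extended his
theorem on groups without splittings to variable curvature. Call a complete
manifold {\it $\kappa$--pinched} if its sectional curvature lies in
$[-\kappa,-1]$; hyperbolic manifolds are $4$--pinched after scaling. In view
of~\cite{B2} one might expect Theorem~\ref{T:finite} to hold for
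$\kappa$--pinched manifolds. Moreover, Kapovich~\cite[Section~1.7]{Kap}
conjectured that intersection numbers of surfaces in $\kappa$--pinched
$4$--manifolds are bounded in terms of the genera and $\kappa$. Both
statements fail.

\begin{thm}\label{T:example}
For every $\kappa>4$ there are oriented $\kappa$--pinched $4$--manifolds
$N_1,N_2,\dots$, all homotopy equivalent to one finite complex, such that the
intersection form of $N_s$ is the sum of $\langle\pm s(s-1)\rangle$ and a
zero form. A generator of the first summand is represented by a map of the
closed surface of genus two.
\end{thm}

Thus some hypothesis on $\pi$ is necessary in variable curvature. It is
enough to exclude splittings over large subgroups.

\begin{thm}\label{T:pinched}
Let $\pi$ be finitely presented with finite Betti numbers. Suppose that each
one-ended free factor of $\pi$ either is virtually nilpotent, or has no
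nontrivial splitting over a virtually nilpotent group of Hirsch length
$\ge n/2-1$. Then, for each $\kappa$, the oriented $\kappa$--pinched
$n$--manifolds with fundamental group isomorphic to $\pi$ represent only
finitely many intersection preserving homotopy types.
\end{thm}

For oriented manifolds this contains the theorem of~\cite{B2} just mentioned.
It applies to all word-hyperbolic groups when $n\ge5$. We do not settle the
case of word-hyperbolic groups and $\kappa$--pinched $4$--manifolds. Our
bounds are not effective.

The general plan is the one Kapovich used for surfaces: represent homology
classes by cycles that are bounded outside the thin part, and then study the
thin part directly. Our first step extends to arbitrary finitely presented
groups a theorem on $3$--manifolds due to Thurston~\cite{Thu} and
Canary--Minsky--Taylor~\cite{CMT}. The second step uses the Lie algebra of
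the horospherical group, and Theorem~\ref{T:example} shows that curvature
bounds cannot replace it.

\paragraph{Outline of the paper.}
Theorem~\ref{T:example} is proved in Section~\ref{S:examples}.
Section~\ref{S:elementary} recalls facts about elementary subgroups, and
Section~\ref{S:degeneration} describes how representations degenerate.
Section~\ref{S:definable} estimates intersections of simplices, and
Section~\ref{S:cusps} constructs fillings in cusps. These are combined in
Section~\ref{S:main}. The remaining results stated above are deduced in
Sections~\ref{S:types} and~\ref{S:bundles}.

\section{Examples}\label{S:examples}

To prove Theorem~\ref{T:example} we build a cusp in which two distant
conjugates of one element are short at two different places. At each place we
attach a punctured torus, as in the Maskit combination theorem.

\paragraph{The cusp.}
Fix an integer $s\ge1$ and a small $\delta>0$. The large numbers $T$ and $R$
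will be chosen below. Let $E$ be the quotient of $\R^3$ by the integral
Heisenberg group generated by
$$\mathsf x(x,y,z)=(x+1,y,z),\quad \mathsf y(x,y,z)=(x,y+R,z+x),\quad
\mathsf z(x,y,z)=(x,y,z+1).$$
Note that $\mathsf y^s\mathsf x\mathsf y^{-s}=\mathsf x\mathsf z^s$. Choose
smooth functions as follows:
\begin{itemize}
\item $\vartheta$ has period $1$, and $\tau+\vartheta(\tau)$ equals $0$ near
$\tau=1/4$ and equals $s$ near $\tau=3/4$;
\item $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$;
\item $a=1$ on $(-\infty,2]$, $a=2$ near $+\infty$, and $0\le a'\le\delta$.
\end{itemize}
Put $f(t)=10\exp(-\int_0^ta)$ and
$\varphi(y,t)=y/R+\chi(t-T)\vartheta(y/R)$. The orthonormal coframe
$$\theta^0=dt,\quad\theta^1=e^{-t}dx,\quad\theta^2=e^{-t}dy,\quad
\theta^3=f\,(dz-\varphi\,dx)$$
defines a complete metric on $E\times\R$. We have
$d\theta^i=-\theta^0\wedge\theta^i$ for $i=1,2$, and
$$d\theta^3=-a\,\theta^0\wedge\theta^3+P\,\theta^1\wedge\theta^2
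-Q\,\theta^0\wedge\theta^1,\qquad
P=fe^{2t}\varphi_y,\quad Q=fe^t\varphi_t .$$
The curvature components are universal polynomials in $a,P,Q$ and their
derivatives along $\partial_t$ and $e^t\partial_y$. When $P=Q=0$, the
curvature operator is diagonal, and the coordinate planes have curvatures
$-1$, $-a$ and $-a^2+a'$. These lie in $[-4,-1+\delta]$.

The function $fe^{2t}$ is bounded. Hence $Q$ and $\partial_tQ$ are
$O(e^{-T})$, uniformly in $R$. For fixed $T$, the functions $P$,
$\partial_tP$, $e^t\partial_yP$ and $e^t\partial_yQ$ are $O(1/R)$; note that
the last two vanish for $t\ge T+1$. Choosing $\delta$, then $T\ge2$, then
$R$, we obtain a metric that is $\kappa$--pinched after rescaling. We
postpone the rescaling to the end.

\paragraph{The gluing.}
Let $(y_1,s_1)=(R/4,0)$ and $(y_2,s_2)=(3R/4,s)$. For $j=1,2$ put
$$y'=y-y_j,\qquad z'=10(z-s_jx),\qquad h=e^t,\qquad
r=(y'^2+z'^2+h^2)^{1/2}.$$
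If $R$ is large, the metric on $\{r<3\}$ is
$h^{-2}(dx^2+dy'^2+dz'^2+dh^2)$. We get two disjoint subsets $V_1,V_2$ of
$E\times\R$, each isometric to the set $\{r<3\}$ in
$\mathbf H^4/\langle x\mapsto x+1\rangle$. The fundamental group of $V_j$ is
generated by $\mathsf x\mathsf z^{s_j}$.

Let $\Gamma$ be a Fuchsian group acting on the plane $y'=z'=0$, whose
quotient is a once punctured torus of finite area with cusp group
$\langle x\mapsto x+1\rangle$. By Shimizu's lemma the cusp neighborhood
$\{h>1\}$ embeds in the quotient. Let $S$ be the complement of $\{h>2\}$ in
this surface. The orthogonal projection of $\mathbf H^4$ to the plane is
$(x,y',z',h)\mapsto(x,r)$. The preimage of $S$ in $\mathbf H^4/\Gamma$ is the
product of $S$ and an open disc, with disc coordinate $(y',z')/r$. Its
boundary has a neighborhood in $\mathbf H^4/\Gamma$ isometric to
$\{1<r<3\}\subset V_j$.

Remove $\{r<2\}$ from $V_1$ and $V_2$, and glue in two copies of this
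product. The result $N_s$ is orientable and has the same curvature bounds. It
is complete, because the gluing collars have width bounded below.

The complement of the removed sets retracts, by increasing $t$, to
$E\times[3,\infty)$. So $N_s$ is homotopy equivalent to $E$ with two copies
of $S$ attached along the circles $c_j=\{y=y_j,\ z=s_jx\}$. Both circles are
freely homotopic to $\mathsf x$, so the homotopy type is independent of $s$.

\paragraph{The intersection form.}
Let $A$ be a singular annulus in $E$ with $\partial A=c_1-c_2$. Form a genus
two surface $\Sigma$ from the two copies of $S$, the two vertical annuli that
run from their boundaries to the level $t=3$, and $A\times\{3\}$. Then
$H_2(N_s)=\Z[\Sigma]\oplus H_2(E)$. The second summand pairs trivially with
everything, since it can be pushed to $t=+\infty$.

Form a second copy of $\Sigma$ by moving the copies of $S$ slightly in the
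positive $y$--direction and using the level $t=4$. The only intersections are
between $A\times\{3\}$ and the new vertical annuli. Thus
$[\Sigma]^2=\pm A\cdot(c_1'-c_2')$, where $c_j'$ is $c_j$ moved slightly in
the positive $y$--direction.

For $y\in[0,R]\setminus\{y_1,y_2\}$, let $w(y)\in\Z^2$ be the homology class
of the intersection of $A$ with the torus at $y$, written in the basis
$\mathsf x,\mathsf z$. With suitable orientations, $w$ jumps by $(1,0)$ at
$y_1$ and by $-(1,s)$ at $y_2$, and is otherwise locally constant. If
$w(0)=(i,j)$, then $w(R)=(i,j-s)$. Also $w(R)=\mathsf y_*w(0)=(i,j+i)$, so
$i=-s$. Therefore, up to sign,
$$[\Sigma]^2=\det\begin{pmatrix}1-s&j\\1&0\end{pmatrix}
-\det\begin{pmatrix}-s&j-s\\1&s\end{pmatrix}=s^2-s .$$
This proves Theorem~\ref{T:example}.\qed

\section{Elementary subgroups}\label{S:elementary}

Let $N=X/\Gamma$ be a $\kappa$--pinched $n$--manifold with universal cover
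$X$. Write $\ell(\gamma)=\inf_xd(x,\gamma x)$. A point is
{\it $\epsilon$--thick} if every nontrivial element of $\Gamma$ moves it by
at least $\epsilon$. The next two facts are standard;
see~\cite{BGS,Bow1,Bow2}.

\begin{fact}\label{F:elementary}
A subgroup of $\Gamma$ either contains a nonabelian free group, or is
finitely generated and virtually nilpotent. In the second case it is called
{\it elementary}. A nontrivial elementary subgroup is either
{\it loxodromic} (infinite cyclic, translating an axis) or {\it parabolic}
(preserving the horospheres at a point at infinity). It lies in a unique
maximal elementary subgroup, and the latter is its own normalizer.
\end{fact}

\begin{fact}\label{F:margulis}
There is $\mu=\mu(n,\kappa)>0$ such that the sets
$$U(\Lambda)=\{x: d(x,\lambda x)<\mu\text{ for some }
\lambda\in\Lambda\setminus\{1\}\}$$
are disjoint for distinct maximal elementary subgroups $\Lambda$. If $x$ is
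$\epsilon$--thick, the number of points of $\Gamma x$ in any ball of radius
$R$ is bounded in terms of $n,\kappa,\epsilon,R$.
\end{fact}

For a nontrivial elementary group $\Lambda$, let $\psi_t$ move each point a
distance $t$ toward the parabolic fixed point, or toward the nearest point of
the axis, stopping on arrival. This map commutes with $\Lambda$. It is
$1$--Lipschitz, being the gradient flow of a convex function. Comparison with
the hyperbolic plane gives, for $c\in\Lambda$,
\begin{equation}\label{E:flow}
d(x,cx)\le R\quad\Longrightarrow\quad
d(\psi_tx,c\,\psi_tx)\le2\ell(c)+C(R)e^{-t}.
\end{equation}
In particular, a homology class that comes from a parabolic subgroup can be
pushed out of every compact subset of $N$. It therefore has zero intersection
with every class. Rational combinations of such classes will be called
{\it cuspidal}.

\begin{lem}\label{L:thick}
Suppose a nonelementary subgroup of $\Gamma$ is generated by elements that
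move $x$ by at most $R$. Then all points within distance $R$ of $x$ are
$\epsilon$--thick, for some $\epsilon=\epsilon(n,\kappa,R)>0$.
\end{lem}

\begin{proof}
Join $x$ to its images under the generators. The translates of these segments
under the subgroup form a connected invariant set. If this set were covered
by the sets $U(\Lambda)$, it would lie in one of them, and the subgroup would
be elementary. So there is a $\mu$--thick point $x'$ with $d(x,x')\le R$. If
$d(x,y)\le R$ and $\gamma\ne1$ moves $y$ by less than $1/j$, then
$\gamma,\dots,\gamma^j$ move $x'$ by at most $4R+1$. Now
Fact~\ref{F:margulis} bounds $j$.
\end{proof}

\section{Degenerations of representations}\label{S:degeneration}

Let $\pi$ be finitely presented, let $N_k=X_k/\Gamma_k$ be $\kappa$--pinched
$n$--manifolds, and let $\rho_k\colon\pi\to\Gamma_k$ be isomorphisms. Put
$\ell_k(g)=\ell(\rho_k(g))$. From now on, ``bounded'' and $O(\cdot)$ refer to
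$k\to\infty$, and ``fixed'' means independent of $k$. Write
$$\pi=P_1*\dots*P_r*F,$$
where the $P_i$ are one-ended and $F$ is free.

We use graphs of spaces $K$ whose vertex and edge spaces are pointed
aspherical complexes, with pointed attaching maps. A vertex or edge space
with infinite cyclic group is taken to be a circle. For a vertex $u$, let
$K_u^+$ be the mapping cylinder of $\bigsqcup_eK_e\to K_u$, where $e$ runs
over the edges at $u$. Its free ends are denoted by $K_e\times0$. The base
points of the vertex spaces and of these ends, and all their lifts, are
called {\it marked}.

\begin{thm}\label{T:structure}
After passing to a subsequence, and precomposing each $\rho_k$ with an
automorphism that acts trivially on $H_p(\pi)$ for all $p\ge2$, there are a
finite graph of spaces $K$, whose components are classifying spaces for the
$P_i$, and $\rho_k$--equivariant maps $f_k\colon\tilde K\to X_k$ with the
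following properties. Here $\tilde K$ is the induced cover with deck
group~$\pi$.
\begin{enumerate}
\item[\rm(a)] There are two kinds of vertices: vertices $v$ with $G_v$
finitely generated and nonelementary, and vertices $u$ with $G_u$ maximal
elementary in $\pi$. Each edge has nontrivial group and joins vertices of
different kinds. The groups $G_u$ are pairwise nonconjugate, and the type of
$\rho_k(G_u)$ is independent of $k$.
\item[\rm(b)] For any two marked points of $\tilde K_v$, the distance between
their images is bounded.
\item[\rm(c)] If $G_u=\langle c\rangle$ is loxodromic, the marked points of
$\tilde K_u$ are sent to its axis. For any two marked points of
$\tilde K_u^+$, the projections of their images to the axis are
$O(\ell_k(c))$ apart.
\end{enumerate}
\end{thm}

Let $P$ be one of the $P_i$. An element or subgroup of $P$ is
{\it universally elliptic} if it fixes a point in every simplicial $P$--tree
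with elementary edge stabilizers. We use two published theorems.

\begin{fact}[{\cite{FP}, \cite[Theorems 1 and 4]{GL}}]\label{F:JSJ}
The group $P$ has a minimal splitting with elementary, universally elliptic
edge groups, in which every vertex group is finitely generated and is
elementary, universally elliptic, or {\it of surface type}. The last means
that it is the group of a compact surface $\Sigma$ with $\chi(\Sigma)<0$, and
that the incident edge groups lie in boundary subgroups.

This is the JSJ decomposition over slender groups. By
Fact~\ref{F:elementary}, slender means elementary, and the fibers of the
quadratically hanging vertices are trivial. Their orbifolds are surfaces
because $P$ is torsion-free.
\end{fact}

\begin{fact}[\cite{Gui}]\label{F:approx}
A minimal stable action of a finitely presented group on an $\R$--tree $T$ is
a limit, in the equivariant Gromov topology, of actions on simplicial trees
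in which each edge stabilizer has a normal subgroup that fixes an arc of $T$
and has abelian quotient. In particular, translation lengths converge.
\end{fact}

\begin{lem}\label{L:elliptic}
A universally elliptic element of $P$ fixes a point in every $\R$--tree on
which $P$ acts with elementary arc stabilizers.
\end{lem}

\begin{proof}
Elementary subgroups satisfy the ascending chain condition by
Fact~\ref{F:elementary}, so the action is stable. If the element were
hyperbolic, it would be hyperbolic in a simplicial approximation of the
minimal subtree. The edge stabilizers of that approximation contain no
nonabelian free group, so they are elementary. This is a contradiction.
\end{proof}

We also need a form of Bers' theorem.

\begin{lem}\label{L:bers}
Let $\Sigma$ be a compact surface with $\chi(\Sigma)<0$, and let
$\pi_1(\Sigma)$ act isometrically on a Hadamard manifold of curvature
$\le-1$. Suppose the boundary curves have translation length at most $b$,
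where $b\ge1$. Then $\Sigma$ can be cut into pairs of pants and M\"obius
bands along essential curves of translation length at most $C(\Sigma)b$.
\end{lem}

\begin{proof}
By induction it is enough, when $\Sigma$ is not a pair of pants, to find one
two-sided simple closed curve of translation length $\le Cb$ that is neither
trivial nor peripheral.

Triangulate $\Sigma$ with one vertex on each boundary circle. Take an
equivariant map with ruled geodesic triangles whose boundary edges have
length $\le2b$. These triangles have uniformly bounded area. Smooth the map,
pull back the metric, and add a small Riemannian metric. We get a metric on
$\Sigma$ with area $\le C$ and boundary lengths $\le3b$, in which each closed
curve is at least as long as its translation length.

Suppose $\Sigma$ is orientable. Attach a flat cylinder of modulus one to each
boundary circle, so that the area becomes at most $Cb^2$. In the complete
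conformal hyperbolic metric on the interior, the peripheral geodesics have
uniformly bounded length. Bers' theorem and the collar lemma~\cite{Bus} give
an essential nonperipheral annulus of modulus $\ge1/C$. By the length--area
inequality it has a core curve of length $\le Cb$ in our metric. Retracting
the cylinders does not increase this length.

Suppose $\Sigma$ is nonorientable. Cap its boundary circles by round
hemispheres. The systolic inequality for closed surfaces other than the
sphere~\cite{Gro} gives a noncontractible loop of length $\le Cb$. Push it
off the caps without increasing its length, put it in general position, and
extract a simple loop that is noncontractible in the capped surface. If this
loop is one-sided, use the boundary of its regular neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:structure}]
By the Kurosh theorem, an elementary subgroup of $\pi$ that meets $P_i$
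nontrivially lies in $P_i$. So we may treat one factor $P$ at a time. If $P$
is elementary we use a single vertex. Assume it is not.

{\it Step 1: the splitting.}
Start with Fact~\ref{F:JSJ}. Since $P$ is one-ended, the edge groups are
nontrivial. Every boundary subgroup of a surface vertex contains an incident
edge group, for otherwise an essential arc would give a free splitting of
$P$. So the boundary curves are universally elliptic. Let $b_k$ be the
maximum of $1$ and their translation lengths.

Apply Lemma~\ref{L:bers} to each surface vertex. There are finitely many
decompositions up to homeomorphisms that fix the boundary pointwise and
preserve the orientation, if there is one. After precomposing with such
homeomorphisms and passing to a subsequence, we have a fixed decomposition
whose curves satisfy $\ell_k=O(b_k)$. Refine the splitting along these
curves, and let $T_0$ be its tree. Each nonelementary vertex group of $T_0$
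is universally elliptic or is the group of a pair of pants.

Next we pass to the tree of cylinders~\cite{GL}. For a maximal elementary
$\Lambda\le P$, let $Y_\Lambda$ be the union of the edges of $T_0$ whose
stabilizers lie in $\Lambda$, and suppose it is nonempty. Being slender,
$\Lambda$ fixes a vertex or preserves a line. In the second case, if there is
no fixed vertex, the action on the line has nontrivial kernel, since
otherwise $\Lambda$ would act freely on $T_0$. So the line lies in
$Y_\Lambda$. The stabilizer of an edge of $Y_\Lambda$ fixes the segment
joining that edge to the vertex or line, and hence this segment lies in
$Y_\Lambda$. Thus $Y_\Lambda$ is a subtree, with stabilizer $\Lambda$.

Two of these subtrees can meet only in a single nonelementary vertex.
Therefore the incidence graph of the nonempty $Y_\Lambda$ and the
nonelementary vertices of $T_0$ is a tree $T$. The corresponding graph of
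spaces satisfies (a), after passing to a subsequence.

{\it Step 2: the maps.}
Fix finite generating sets $S_v$ of the nonelementary vertex groups, and put
$$D_k=\max_v\ \inf_{x\in X_k}\ \max_{g\in S_v}\ d(x,\rho_k(g)x).$$
Send the base point of $\tilde K_v$ to a point that $S_v$ moves by at most
$D_k+1$. For loxodromic $G_u$, send the base point of $\tilde K_u$ to the
axis. Extend these choices to an equivariant map $f_k$.

Let $e$ be an edge at a loxodromic vertex $u$, with
$G_e=\langle c_e\rangle$. Lift the arc that joins the base points of the
annulus $K_e\times[0,1]$. Precomposing $f_k$ with a Dehn twist in the annulus
moves the image of one endpoint by $\rho_k(c_e)$ relative to the other. After
twisting we may assume that the two images have projections to the axis at
most $\ell_k(c_e)$ apart. (This use of twists comes from the shortening
argument of Rips and Sela~\cite{RS}.) The twists in different annuli do not
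interfere, and they change $\rho_k$ on each vertex group by a conjugation.
Since $\tilde K_u^+$ has finitely many $G_u$--orbits of marked points, (c)
follows.

Each automorphism used so far is induced by a homeomorphism of a graph of
spaces that is supported in a surface $\Sigma$ and fixes $\partial\Sigma$. If
$\partial\Sigma\ne\emptyset$, it changes a class of degree $p\ge2$ by an
element of the image of $H_p(\Sigma)=0$. If $\Sigma$ is closed, it acts
trivially on $H_2(\Sigma)$ by our orientation convention.

{\it Step 3: $D_k$ is bounded.}
This will prove (b). Suppose $D_k\to\infty$ along a subsequence, and take all
limits along a nonprincipal ultrafilter. Pointed limits of the rescaled
spaces $D_k^{-1}X_k$ are $\R$--trees~\cite{Bes,Pau}. If each element of a
subgroup moves the base points by $O(D_k)$, the subgroup acts on the limit,
with translation lengths $\lim\ell_k(g)/D_k$.

Such an action has elementary arc stabilizers; compare~\cite[Section~2]{B2}.
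Indeed, any finitely many commutators of elements fixing an arc have
displacement tending to zero at the midpoints of approximating segments. By
Fact~\ref{F:margulis}, the stabilizer is abelian or normalizes a nontrivial
elementary subgroup.

A vertex group that realizes the maximum $D_k$ acts on its limit tree without
a fixed point. By Serre's lemma it contains an element $g$ with
$\lim\ell_k(g)/D_k>0$, and for a pair of pants we can take $g$ to be one of
the three cuffs. In that case $\lim b_k/D_k>0$, and we replace $g$ by a
boundary curve of one of the original surfaces. In either case we obtain a
universally elliptic element $g$, fixing a nonelementary vertex $v_0$ of $T$,
with $\lim\ell_k(g)/D_k>0$.

Call an elementary vertex {\it long} if its group is loxodromic with a
generator $c$ such that $\lim\ell_k(c)/D_k>0$. For such a vertex
$\ell_k(c)=O(D_k)$. A point that a fixed nontrivial power of $c$ moves by
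$O(D_k)$ lies within $O(D_k)$ of the axis. So, by (c), any two marked points
of $\tilde K_u^+$ have images $O(D_k)$ apart when $u$ is long.

Consider the subgraph of $T$ spanned by the nonelementary vertices and the
long vertices. Let $T'$ be its component containing $v_0$, and let $G'$ be
the stabilizer of $T'$. Any two marked points over $T'$ have images $O(D_k)$
apart. Thus $G'$ acts on a limit tree $T_\infty$, and $g$ is hyperbolic
there. The stabilizer of an edge leaving $T'$ is finitely generated, and each
of its elements has translation length zero in $T_\infty$. Hence it fixes a
point of $T_\infty$.

Replace the translates of $T'$ in $T$ by copies of $T_\infty$, attaching the
remaining edges equivariantly at these fixed points. We obtain an action of
$P$ on an $\R$--tree with elementary arc stabilizers, in which $g$ is
hyperbolic. This contradicts Lemma~\ref{L:elliptic}.
\end{proof}

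\section{Definable chains}\label{S:definable}

In this section and the next, $X$ is a fixed hyperbolic space and chains have
rational coefficients. {\it Definable} refers to the o-minimal structure
$\R_{\mathrm{an},\exp}$; see~\cite{DM}. The space $X$, its isometry group and
the action are semialgebraic. Distances, geodesics and nearest point
projections are definable, and so is the exponential map of $\Isom(X)$ on a
ball. Hence the {\it straight} simplices, obtained by iterated geodesic
coning, form a definable family. We use two properties: a definable map is
$C^1$ on the strata of a finite stratification, and the finite members of a
definable family of sets have bounded cardinality.

For singular simplices $\sigma,\tau$ in $X$ and a discrete group $\Gamma$,
let $\nu(\sigma,\tau)$ be the number of $\gamma\in\Gamma$ such that the
images of $\gamma\sigma$ and $\tau$ meet.

\begin{lem}\label{L:count}
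For every definable family of singular simplices in $X$ there is a constant
$C$ with the following property. Let $N=X/\Gamma$ be an oriented manifold.
Let $z=\sum r_i\sigma_i$ and $z'=\sum r'_j\tau_j$ be chains in $N$ of
complementary degrees, written using lifts from the family. If $z'$ is a
cycle whose support misses that of $\partial z$, then
$$|z\cdot z'|\le C\sum_{i,j}|r_ir'_j|\,\nu(\sigma_i,\tau_j).$$
\end{lem}

\begin{proof}
Glue the simplices of $z$ along the faces that coincide in $N$, and subdivide
barycentrically twice. We get a finite simplicial complex $Q$ and an
equivariant map $f\colon\tilde Q\to X$ of its $\Gamma$--cover. To the
vertices $a$ of $\tilde Q$ assign elements $Y_a$ of the Lie algebra of
$\Isom(X)$, with $Y_{\gamma a}=\mathrm{Ad}(\gamma)Y_a$. Replace $f(y)$ by
$$\exp\Bigl(\sum_at_a(y)Y_a\Bigr)f(y),$$
where the $t_a$ are the barycentric coordinates.

For small $Y$ this changes neither $z\cdot z'$ nor the disjointness of any
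disjoint pair $\gamma\sigma_i,\tau_j$. For each $y$, the new image depends
submersively on $Y$. Stratify the simplices and apply parametric
transversality. For generic small $Y$, the simplices $\gamma\sigma_i$ and
$\tau_j$ intersect only in their open strata, transversally, at finitely many
pairs of points. These finite sets belong to one definable family, with
parameters $\sigma_i,\tau_j,\gamma,Y$. So their cardinalities are uniformly
bounded.
\end{proof}

A {\it cell} is a sequence $\sigma=(\sigma_k)$ of singular simplices of $X$
that belong to one definable family. A {\it chain of cells} is a finite
linear combination of cells with fixed coefficients, regarded as a sequence
of chains in quotients of $X$. We usually omit the index $k$.

The {\it bar complex} of a group $G$ is spanned by the tuples
$(g_0,\dots,g_p)$ modulo left translation. If $G$ acts on $X$, $a$ is a bar
chain and $x\in X$, we write $a[x]$ for the chain in $X/G$ formed by the
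straight simplices with vertices $g_0x,\dots,g_px$.

\section{Chains in cusps}\label{S:cusps}

The {\it vertical lines} of a parabolic group are the geodesics that end at
its fixed point.

\begin{prop}\label{P:cusp}
Let $\Lambda$ be a finitely generated torsion-free nilpotent group with
discrete faithful parabolic representations $\rho_k$ in $\Isom(X)$. Let $G_e$
be finitely many subgroups of $\Lambda$, and let $x_e=x_{e,k}$ be points such
that
\begin{enumerate}
\item[\rm(i)] $d(x_e,\rho_k(g)x_e)$ is bounded for each $g\in G_e$;
\item[\rm(ii)] $d(x_e,\rho_k(\lambda)x_e)$ is bounded away from zero for each
$\lambda\in\Lambda\setminus\{1\}$.
\end{enumerate}
Let $a_e$ be fixed bar cycles of the $G_e$ whose sum is a boundary in
$\Lambda$. Then, along a subsequence, there are chains of cells $B$ and $W$
with
$$\partial(B+W)=\sum_ea_e[x_e]\qquad\text{in }X/\rho_k(\Lambda)$$
and the following properties.
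\begin{enumerate}
\item[\rm(1)] Each cell of $B$ and of $\partial W$ has a lift contained in a
ball of bounded radius about some $x_e$.
\item[\rm(2)] For any cells $\sigma,\tau$ of $W$, there are boundedly many
$\lambda\in\Lambda$ such that $\rho_k(\lambda)\sigma$ and $\tau$ meet a
common vertical line.
\end{enumerate}
Given finitely many systems $(a_e)$, one can arrange that {\rm(2)} also holds
for cells of different chains $W$.
\end{prop}

\begin{proof}
We treat all systems at once, using the same auxiliary points and paths.

{\it Coordinates.}
Put the fixed point at infinity and write $X=\fn\times(0,\infty)$. Here
$\fn=\fv\oplus\fz$ is an orthogonal sum, $\fz=[\fn,\fn]$ is central, and the
group law is $w\cdot w'=w+w'+\frac12[w,w']$. The algebra $\fn$ is abelian or
of Heisenberg type~\cite{CDKR}. In particular, for $\zeta\in\fz^*$,
\begin{equation}\label{E:Htype}
\det\zeta([\cdot,\cdot])=|\zeta|^{\dim\fv}
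\quad\text{in an orthonormal basis of }\fv .
\end{equation}
Left translations and the dilations $(v,z,s)\mapsto(rv,r^2z,rs)$ are
isometries. An element $\lambda\in\Lambda$ acts by
$(w,s)\mapsto(l(\lambda)\cdot m(\lambda)w,s)$, where $m(\lambda)$ is an
orthogonal automorphism of $\fn$. All these maps are affine. By homogeneity,
an affine simplex whose vertices are a bounded distance apart has bounded
diameter in $X$.

We put the action in a normal form, which is a case of Auslander's Bieberbach
theorem~\cite{Aus}. Let $\fn_0=\fv_0\oplus\fz_0$ be the subalgebra fixed by
$m(\Lambda)$, and let $\fn_1=\fv_1\oplus\fz_1$ be its orthogonal complement.
Since $\fn_1$ is spanned by the vectors $m(\lambda)w-w$, we have
$[\fn_0,\fn_1]\subset\fn_1$.

A nilpotent group of Euclidean isometries has a fixed point if its linear
parts have no common nonzero fixed vector. To see this, assume the linear
action is irreducible and take a nontrivial central isometry. Its minimal
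translation vector is invariant, hence zero. Its fixed set is then a proper
invariant affine subspace, hence a point.

Apply this to the action of $\Lambda$ on the quotient $\fv_1$ of $\fn$. After
conjugating by a left translation, $l(\Lambda)\subset\fn_0\oplus\fz_1$. Apply
it again to the quotient $\fz_1$ of $\fn_0\oplus\fz_1$, to get
$l(\Lambda)\subset\fn_0$. Now $l$ is a discrete faithful homomorphism. It
therefore extends to an embedding in $\fn_0$ of the real Malcev completion
$\fl$ of $\Lambda$, which we identify with its Lie algebra. The pair
$\Lambda\subset\fl$ is fixed, while the embedding depends on $k$. For
$x=(w,s)$, let $\bar x$ be the orthogonal projection of $w$ to $\fn_0$. Then
$\overline{\lambda x}=\lambda\cdot\bar x$.

{\it The filling.}
The following operations change $a_e[x_e]$ by the boundary of a chain of
cells that stay a bounded distance from $x_e$. We absorb these chains
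in~$B$.
\begin{itemize}
\item Moving $x_e$ a bounded distance.
\item Replacing $a_e$ by a fixed homologous cycle of $G_e$.
\item Replacing the straight simplices by cells of bounded diameter with the
same vertices, equivariantly and compatibly with faces.
\end{itemize}
For the first and third, use the geodesic homotopy.

Let $a\langle x\rangle$ be defined like $a[x]$, but with affine simplices.
For a path $\omega$, let $a\langle\omega\rangle$ be the prism chain swept out
by $a\langle\omega(\tau)\rangle$. Fix a bar chain $A$ of $\Lambda$ with
$\partial A=\sum a_e$. We shall choose a point $x_0$ and polygonal paths
$\omega_e$ from $x_0$ to $x_e$, with boundedly many sides, and put
$$W=A\langle x_0\rangle+\sum_ea_e\langle\omega_e\rangle,\qquad
\partial W=\sum_ea_e\langle x_e\rangle .$$
This gives (1).

Let $D\subset\fl$ be the convex hull of the entries of fixed tuples
representing the simplices of $A$ and of the $a_e$. Right translations are
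affine. So if $y$ lies in one of our simplices based at $x$, then
$\bar y\in D\cdot\bar x$. Suppose $y$ and $y'$ lie in simplices based at
points $x$ and $x'$ of the paths, and that $\lambda y$ and $y'$ are on the
same vertical line. Then
\begin{equation}\label{E:lambda}
\lambda\in D\cdot\bar x'\cdot\bar x^{-1}\cdot D^{-1}.
\end{equation}
To prove (2), it suffices to confine $\bar x'\cdot\bar x^{-1}$ in this
situation to a fixed compact subset of $\fl$. Along a subsequence, one of the
following cases occurs for all $k$.

{\it Case 1: $\fn_1=0$ and $\fl\ne\fn$.}
Then $\fl+\fz\ne\fn$, so some nonzero linear function $h$ on $\fn$ vanishes
on $\fl+\fz$. As a function on $X$ it is $\Lambda$--invariant and constant on
vertical lines. Perturb the $x_e$ so that the values $h(x_e)$ are distinct.
Join the points by segments in order of increasing $h$. Let $x_0$ be the
first of them, and let the $\omega_e$ be initial parts of this polygonal
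line. In~\eqref{E:lambda} we have $h(x)=h(y)=h(y')=h(x')$, and so $x=x'$.

{\it Case 2: $\fl=\fn$.}
Identify $\fn$ with the fixed algebra $\fl$. Then $\fz$ is fixed, but the
inner product and the projection $\theta_k\colon\fl\to\fz$ along $\fv$ depend
on $k$. Write $x_e=(w_e,s_e)$. We claim that, in a fixed norm $|\cdot|$
on~$\fz$,
\begin{equation}\label{E:position}
\theta_k(g)+[g,w_e]=O(1)\qquad\text{for each }g\in G_e .
\end{equation}
We may assume $\fz\ne0$. By~\eqref{E:Htype}, the bracket determines the norm
on $\fz$ up to a factor, so the $k$th norm is $r_k|\cdot|$. Since
$w_e^{-1}gw_e=g+[g,w_e]$, condition (i) gives
$r_k|\theta_k(g)+[g,w_e]|=O(s_e^2)$. Condition (ii), applied to a nontrivial
element of $\Lambda\cap\fz$, gives $s_e^2=O(r_k)$. This proves the claim.

Consider the following linear equations in the unknowns
$\eta\in\mathrm{Hom}(\fl/\fz,\fz)$ and $w_e'\in\fl$:
$$\eta(g)+[g,w'_e]=0\qquad(g\in G_e).$$
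They are fixed, they are rational, and they reduce to finitely many
equations. By~\eqref{E:position}, the tuple $(\theta_k-\theta_1,(w_e))$ lies
within bounded distance of their solution space. Hence it lies within bounded
distance of a solution in any prescribed rational lattice. Choose the lattice
so that its points satisfy $w'_e\in\Lambda$ and
$\eta(\Lambda)\subset\Lambda\cap\fz$. For such a solution,
$\phi=\mathrm{id}-\eta$ is an automorphism of $\fl$ that preserves $\Lambda$,
and
$$\phi(g)=(w_e')^{-1}gw_e'\qquad(g\in G_e).$$

Replace $\rho_k$ by $\rho_k\circ\phi$ and $x_e$ by $(w_e')^{-1}x_e$. This
changes neither the quotient manifold nor the chains $a_e\langle x_e\rangle$
in it. Under the new identification of $\fl$ with $\fn$, the point $\bar x_e$
is congruent to $w_e-w_e'$ modulo $\fz$, and $w_e-w'_e$ is bounded. Translate
each $x_e$ further by an element of the central lattice $\Lambda\cap\fz$, so
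that $\bar x_e$ itself is bounded. Take $x_0=(0,1)$, and let the $\omega_e$
be affine segments. Then $\bar x$ and $\bar x'$ in~\eqref{E:lambda} are
bounded in $\fl$.

{\it Case 3: $\fn_1\ne0$.}
Since $\fv$ generates $\fn$, we have $\fv_1\ne0$. Let $w^1$ be the
$\fv_1$--component of $w$, and put $h(w,s)=|w^1|$. This function is
$\Lambda$--invariant and constant on vertical lines. We modify the affine
simplices so that $h$ is constant on them.

First we arrange that every simplex $(g_0,\dots,g_p)$ of $a_e$ satisfies
\begin{equation}\label{E:small}
\|m(g_i)-m(g_j)\|\le1/2 .
\end{equation}
Along a subsequence, the homomorphisms $m$ converge to some $m_\infty$. The
group $G_e$ has class at most two. Choose a rational complement to the
derived algebra in its Malcev algebra. Let $\delta_j$ be multiplication by
$j$ on the complement and by $j^2$ on the derived algebra. For a suitably
divisible integer $j_0$, and every $g\in G_e$, there are $g',g''\in G_e$ with
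$$\delta_{j_0j}(g)=(g')^j(g'')^{j^2}\qquad\text{for all }j\ge1 .$$
So $\delta_{j_0j}$ embeds $G_e$ in itself with finite index, and it is
surjective on rational homology.

Take finitely many bar cycles that span $H_*(G_e;\Q)$, and let $g$ range over
the quotients $g_i^{-1}g_{i'}$ of the entries of their simplices. Apply
Weyl's recurrence theorem for polynomials without constant term to the
arguments of the eigenvalues. It gives a fixed $j\ge1$ for which all the
matrices $m_\infty(g')^j$ and $m_\infty(g'')^{j^2}$ are within $1/8$ of the
identity. The images of our cycles under $\delta_{j_0j}$ still span the
homology, and they satisfy~\eqref{E:small} for large $k$. Replace $a_e$ by a
homologous combination of them, and then choose $A$ and $D$.

By~\eqref{E:small}, a point $y=(w,s)$ of a simplex of $a_e\langle x\rangle$
satisfies $h(x)/2\le h(y)\le h(x)$. If $h(x)>0$, replace it by
$$\Bigl(w\cdot\bigl((h(x)/h(y)-1)\,w^1\bigr),\ s\Bigr),$$
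and if $h(x)=0$ leave it unchanged. This correction is definable and
continuous in $x$. It is equivariant, it is compatible with faces, and it
fixes the vertices. It makes $h$ equal to $h(x)$ on the simplex. It does not
change $\bar y$, because $[w,w^1]\in[\fv_0,\fv_1]\subset\fn_1$.

For $x=x_e=(w_e,s_e)$, the affine simplex lies at height $s_e$ within bounded
distance of $x_e$. So $h(x_e)-h(y)=O(s_e)$. Right multiplication by a vector
of $\fv$ of length $O(s_e)$ moves a point at height $s_e$ a bounded distance.
Thus the corrected simplices at $x_e$ have bounded diameter, and we may use
corrected simplices in all the chains $a_e\langle\cdot\rangle$.

Perturb the $x_e$ so that the numbers $h(x_e)$ are positive and distinct. Let
$b\colon[0,\infty)\to\fn_0$ be a piecewise linear interpolation of the values
$b(0)=0$ and $b(h(x_e))=\bar x_e$. Take $x_0=(0,1)$. Along $\omega_e$, let
the height and the $\fn_1$--component vary linearly, and let the
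$\fn_0$--component be $b\circ h$. In~\eqref{E:lambda} we again have
$h(x)=h(x')$, and so $\bar x=b(h(x))=\bar x'$.
\end{proof}

\section{The main theorem}\label{S:main}

Let $\pi$, $\rho_k$, $K$ and $f_k$ be as in the conclusion of
Theorem~\ref{T:structure}. Assume that $N_k$ is oriented and $n\ge3$. We
write $\alpha\cdot_k\beta$ for the intersection number in $N_k$ of the images
of two classes of $H_*(\pi)$.

\begin{thm}\label{T:main}
Suppose that the $N_k$ are hyperbolic, or that $\pi$ satisfies the hypothesis
of Theorem~\ref{T:pinched}. Let $\alpha_1,\dots,\alpha_m\in H_*(K)$ have
positive degrees, and let $\alpha_1,\dots,\alpha_b$ be those of degree $n-1$.
Along a subsequence,
\begin{enumerate}
\item[\rm(1)] $\alpha_i\cdot_k\alpha_j$ is bounded whenever the degrees are
complementary;
\item[\rm(2)] the homomorphisms $\Phi_k\colon\pi\to\Z^b$ given by
$\Phi_k(\gamma)=(\gamma\cdot_k\alpha_i)_{i\le b}$ have only finitely many
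different images.
\end{enumerate}
\end{thm}

\begin{proof}[Proof for hyperbolic manifolds]
We may assume that all $X_k$ are the same space $X$.

{\it Step 0: a finite cover.}
The finitely generated linear group $\pi$ has a neat normal subgroup $\pi'$
of finite index $d$; see~\cite[Theorem~6.11]{Rag}. Subgroups of $\pi'$ have
connected Zariski closure, so its elementary subgroups are nilpotent.
Properties (a)--(c) pass to the graph of spaces $\tilde K/\pi'$. Replacing
the $\alpha_i$ by their transfers multiplies their intersection numbers by
$d$, and replaces $\Phi_k$ by its restriction to $\pi'$. Moreover
$d\,\Phi_k(\pi)\subset\Phi_k(\pi')\subset\Phi_k(\pi)$, so $\Phi_k(\pi')$
determines $\Phi_k(\pi)$ up to finitely many possibilities. Since only
(a)--(c) are used below, we may assume that every $G_u$ is nilpotent.

{\it Step 1: representatives.}
By the Mayer--Vietoris argument, each $\alpha_i$ is represented by a fixed
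cycle $\sum_vz_v+\sum_uz_u$ all of whose vertices are marked. Here $z_v$ lies
in $K_v$ and $z_u$ lies in $K_u^+$. The boundary of $z_u$ is a sum of cycles,
one in each end $K_e\times0$, each with all its vertices at one point.

Apply $f_k$ and straighten. Call a cell {\it bounded} if it lies in a ball of
bounded radius about the image of a fixed marked point of some $\tilde K_v$.
By (b), the chains $z_v$ become chains of bounded cells. By
Lemma~\ref{L:thick}, such balls are uniformly thick. The chain $z_u$ lifts to
$X/\rho_k(G_u)$, where its boundary is $\sum_ea_e[x_e]$. The $a_e$ are fixed
bar cycles of the $G_e$, and $x_e$ is the image of a marked point of
$\tilde K_e\times0$. Conditions (i) and (ii) of Proposition~\ref{P:cusp} hold
by (b) and Lemma~\ref{L:thick}. Along a subsequence, each $u$ is of one of
three kinds.

Suppose $G_u$ is parabolic. Take $B$ and $W$ from Proposition~\ref{P:cusp}.
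Replace $z_u$ by the sum of $B$, the chain $\psi_T(W)$, and the suitably
oriented cylinder swept out by $\psi_t(\partial W)$ for $0\le t\le T$. Choose
$T=T_k$ so large that a nontrivial element of $G_u$ moves every point of the
cells of $\psi_T(W)$ by less than $1/k$. This changes $\alpha_i$ by a
cuspidal class, which affects no intersection number.

Suppose $G_u=\langle c\rangle$ is loxodromic and $\ell_k(c)$ is bounded away
from zero. By (i), $\ell_k(c)$ is bounded, and the $x_e$ lie within bounded
distance of the axis. By (c), $z_u$ is already a chain of bounded cells.

Finally, suppose $G_u=\langle c\rangle$ is loxodromic and $\ell_k(c)\to0$.
Fix $o\in X$. Its stabilizer is compact. So there are $\eta>0$ and $j_0$ such
that every isometry moving $o$ by less than $\eta$ has a power, with exponent
between $1$ and $j_0$, in the exponential of the unit ball of the Lie
algebra. Let $c_e$ generate $G_e$. By~\eqref{E:flow} there is a fixed $t$
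such that $c_e$ moves $x_e'=\psi_tx_e$ by less than $\eta$ for large $k$.
Along a subsequence, we get a fixed $j$ and elements $Y_k$ with
$\rho_k(c_e^j)=\exp Y_k$, such that
$$\tau\mapsto\exp(\tau Y_k)x_e'\qquad(0\le\tau\le1)$$
is a bounded cell. This one-parameter group commutes with $\rho_k(c_e^j)$, so
it translates the axis. The cell therefore projects to a straight segment of
the axis of length $j\ell_k(c_e)$.

If $\deg\alpha_i=1$, put $a_e'=a_e[x_e]$. If $\deg\alpha_i=2$, let $a_e'$ be
the multiple of the above loop that is homologous to $a_e[x_e]$. If
$\deg\alpha_i\ge3$, put $a_e'=0$. In each case $a_e[x_e]-a_e'$ bounds a chain
of bounded cells. Replace $z_u$ by the sum of these chains, the cylinders
along which $\psi_t$ carries the $a_e'$ to the axis, and a chain in the axis.
In degree one, the last chain is $z_u$ straightened after projecting its
vertices. In degree two, it consists of a fixed bar chain at one point of the
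axis, together with prisms along the axis. By (c), the cells of the cylinders
and of the last chain have projections to the axis of length $O(\ell_k(c))$.
The class $\alpha_i$ is unchanged: in degree one we have performed a
homotopy, and in higher degrees $G_u$ has no homology.

In the first and third cases, call the cells of the cylinders, of
$\psi_T(W)$, and of the chain in the axis {\it $u$--cells}. They have the
following properties.
\begin{enumerate}
\item[(U1)] For any two $u$--cells $\sigma,\tau$, boundedly many
$\gamma\in G_u$ satisfy $\gamma\sigma\cap\tau\ne\emptyset$.
\item[(U2)] For every $\epsilon>0$ there is $R(\epsilon)$ such that, for
large $k$, each point of a $u$--cell either lies within $R(\epsilon)$ of some
$x_e$, or is moved by less than $\epsilon$ by a nontrivial element of $G_u$.
\end{enumerate}
Property (U1) follows from Proposition~\ref{P:cusp}(2), or from the bound on
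the projections to the axis. Property (U2) follows from~\eqref{E:flow} and
the choice of $T_k$, once the cylinders are lifted so that they start near
the $x_e$.

{\it Step 2: proof of {\rm(1)}.}
By Lemma~\ref{L:count} it suffices to bound $\nu(\sigma,\tau)$ for any two of
our cells. By Lemma~\ref{L:thick} there is $\epsilon_0>0$ such that our
bounded cells, and the balls of radius $R(\mu)$ about the $x_e$, are
$\epsilon_0$--thick. Let $y\in\gamma\sigma\cap\tau$.

If $y$ is $\epsilon_0$--thick, then by (U2) both $y$ and $\gamma^{-1}y$ lie
within bounded distance of the image of a fixed finite set of marked points,
and these images are uniformly thick. By Fact~\ref{F:margulis} there are
boundedly many such $\gamma$.

If $y$ is not $\epsilon_0$--thick, then $\sigma$ is a $u$--cell and $\tau$ is
a $u'$--cell for some $u,u'$, and (U2) gives
$y\in\gamma U(G_u)\cap U(G_{u'})$. Hence $\gamma G_u\gamma^{-1}=G_{u'}$. So
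$u=u'$ and $\gamma\in G_u$, and (U1) applies.

{\it Step 3: proof of {\rm(2)}.}
Let $Z\subset X$ be the union of all translates of the cells of the cycles
representing $\alpha_1,\dots,\alpha_b$. It is closed and nowhere dense, and
we may assume it is nonempty. Intersecting paths with these cycles defines a
locally constant function $h\colon X\setminus Z\to\R^b$ with
$h(\gamma y)=h(y)+\Phi_k(\gamma)$.

For each of these cells $\sigma$, take an open metric neighborhood $O_\sigma$
so small that it meets only those translates of cells that meet $\sigma$. Any
two points of $O_\sigma\setminus Z$ are joined in $O_\sigma$ by two geodesic
segments and the image under $\sigma$ of a line segment. These paths belong
to a definable family. By Lemma~\ref{L:count} and Step~2, the oscillation of
$h$ on $O_\sigma\setminus Z$ is bounded.

Form a graph whose vertices are the pairs $(\gamma,\sigma)$. Join two
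vertices if the sets $\gamma O_\sigma$ and $\gamma'O_{\sigma'}$ intersect, or
meet the same component of $X\setminus Z$. The graph is connected because $X$
is. Label each vertex, equivariantly, with a value of $h$ on
$\gamma O_\sigma$. The labels of adjacent vertices differ by a bounded
amount.

The group $\pi$ acts on this graph with a fixed number $j$ of vertex orbits.
It is therefore generated by elements that move a given vertex by at most
$2j$. So $\Phi_k(\pi)$ is generated by integer vectors of bounded length,
which proves (2).
\end{proof}

\begin{proof}[Proof under the hypothesis of Theorem~\ref{T:pinched}]
Pass to the minimal subtrees, so that every edge gives a nontrivial
splitting. Then each $G_e$ has Hirsch length less than $n/2-1$. If
$q\ge n/2$, it follows that $H_{q-1}(G_e;\Q)=0$. So a class of degree $q$ is
rationally a sum of classes from the vertex spaces. Since $q\ge2$, those from
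the spaces $K_u$ are cuspidal or zero. Up to a cuspidal class, we obtain a
cycle $z$ made of boundedly many straight simplices of bounded diameter, with
fixed coefficients. By Lemma~\ref{L:thick} its $2$--neighborhood is uniformly
thick. The preimage $\tilde z$ of $z$ in $X_k$ thus has bounded mass in every
unit ball.

Take the Mathai--Quillen Thom form of $TX_k$, in its version supported in the
unit disc bundle~\cite{MQ}. It is a universal expression in the connection
and curvature, so it is bounded in terms of $n$ and $\kappa$. Transfer it to
$X_k\times X_k$ by $(x,\xi)\mapsto(x,\exp_x\xi)$. It remains bounded by Rauch
comparison. Integrating over $\tilde z$ in the first variable gives a closed
form on $N_k$ that is Poincar\'e dual to $z$. This form is bounded, and it is
supported in the closed $1$--neighborhood of $z$.

Represent a class of complementary degree by the straightened cycle
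$\sum z_v+\sum z_u$ of Step~1. If $G_u$ is parabolic, or loxodromic with
length tending to zero, replace $z_u$ by $\psi_T(z_u)$ plus the cylinder over
$\partial z_u$, with $T=T_k$ sufficiently large. By~\eqref{E:flow}, for large
$k$ the support of our form meets only the bounded simplices and the parts of
the cylinders with $t=O(1)$. These have bounded volume, so the integral of
the form is bounded. One of any two complementary degrees is at least $n/2$,
and (1) follows.

For (2), repeat the graph argument of Step~3. Take for $h$ a primitive of the
lifted $1$--forms dual to $\alpha_1,\dots,\alpha_b$, for $Z$ the union of
their supports, and for $O_\sigma$ the $2$--neighborhood of $\sigma$.
\end{proof}

\section{Intersection preserving homotopy types}\label{S:types}

Note that $H_p(\pi)=H_p(K)$ for $p\ge2$, and that
$H_1(\pi)=H_1(K)\oplus H_1(F)$.

\begin{proof}[Proof of Theorem~\ref{T:bound}]
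Otherwise there is a sequence $\rho_k$ with $|\alpha\cdot_k\beta|\to\infty$.
The automorphisms in Theorem~\ref{T:structure} fix $\alpha$ and $\beta$, so
this contradicts Theorem~\ref{T:main}(1).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:finite} and~\ref{T:pinched}]
For $n\le2$ there are finitely many oriented homeomorphism types, so let
$n\ge3$. Suppose the manifolds $N_k$ are pairwise inequivalent. Choose the
$\rho_k$ by Theorem~\ref{T:structure}. Apply Theorem~\ref{T:main} to finitely
many integral classes that span the rational homology of $K$ in positive
degrees.

Along a subsequence, the pairings $\cdot_k$ on $H_*(K)$ are independent of
$k$. This includes the pairing of $H_0$ with $H_n$, which has at most two
possible values. We may also assume that $U=\Phi_k(\pi)$ is independent of
$k$. The restriction of $\Phi_k$ to $P=P_1*\dots*P_r$ is independent of $k$;
let $U_0$ be its image.

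Each $\Phi_k$ induces an epimorphism $F\to U/U_0$. The group
$\mathrm{Aut}(F)$ has finitely many orbits on such epimorphisms. Indeed, it
is transitive on the epimorphisms onto the free part of $U/U_0$, and there
are finitely many homomorphisms to the torsion part. After precomposing with
automorphisms of $F$ and passing to a subsequence, these epimorphisms all
agree.

Let $t_1,\dots,t_j$ be a basis of $F$. Then
$\Phi_1(t_i)-\Phi_k(t_i)=\Phi_k(g_i)$ for some $g_i\in P$. Precompose
$\rho_k$ with the automorphism that fixes $P$ and sends $t_i$ to $t_ig_i$.
Now $\Phi_k=\Phi_1$ for all $k$.

The automorphisms in the last two paragraphs fix $P$, so they do not change
the pairing on $H_*(K)$. Thus $\cdot_k$ is independent of $k$ on all of
$H_*(\pi)$. A homotopy equivalence inducing $\rho_{k+1}\circ\rho_k^{-1}$ is
then intersection preserving, which is a contradiction.
\end{proof}

\section{Normal bundles}\label{S:bundles}

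We follow the deduction in~\cite[Section~13]{B1}, with Theorem~\ref{T:bound}
in place of the compactness theorem. Two results from that section are used.
First, an oriented vector bundle of given rank over a finite complex is
determined up to finitely many possibilities by its rational Euler and
Pontrjagin classes~\cite[Proposition~13.1]{B1}. Second, the normal bundles of
immersions of a closed manifold in hyperbolic $n$--manifolds have only
finitely many total Pontrjagin classes~\cite[proof of Corollary~13.4]{B1}.

\begin{proof}[Proof of Corollary~\ref{C:bundles}]
Let $p=\dim M$ and $q=n-p$. If $p\le1$ or $q\le1$, the bundles are trivial.
Otherwise it remains to show that their rational Euler classes form a finite
set. Finite covers induce injections on rational cohomology, so we may
replace $M$ by an orientable cover of degree at most two. Lift the embedding
to the corresponding cover $N$ of the target. It now induces an isomorphism
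of fundamental groups, and $N$ is orientable.

The Euler class $e$ of the normal bundle satisfies
$\langle e,\beta\rangle=\pm[M]\cdot\beta$ for $\beta\in H_q(M)$. Apply
Theorem~\ref{T:bound} to the images in $H_*(\pi_1(M))$ of $[M]$ and of
finitely many generators of $H_q(M)$. The integers $\langle e,\beta\rangle$
are bounded independently of the embedding, as required.
\end{proof}

\end{document}
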